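# Dehn Functions of Groups and Squares of Time Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We simulate an arbitrary nondeterministic Turing machine with time function $T(n)\ge n$ in a finitely presented group whose smallest isodiametric function is equivalent to $T(n)$. The Dehn function of this group is equivalent to $T(n)^2$ if $T$ is superadditive, and also if $T^2$ is superadditive and at least cubic. The theorem of Sapir, Birget and Rips gives $T^3$ and $T^4$, and the best later bound for the Dehn function is $T^{2+\varepsilon}$. The exponent $2$ cannot be lowered. As a consequence we determine the isoperimetric spectrum with no complexity-theoretic assumption. For $\alpha\ge2$, the function $n^\alpha$ is equivalent to a Dehn function if and only if $\alpha$ can be approximated to $m$ digits, in a sense made precise below, by an $\exists\forall$-computation of length $2^{O(2^m)}$.

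## 1. Preliminaries

The *Dehn function* $d(n)$ of a finite presentation is the least number such that every trivial word of length at most $n$ bounds a van Kampen diagram with at most $d(n)$ cells. Bounding the diameter instead of the number of cells gives the *smallest isodiametric function*. We write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn+C$ for some $C$, and call $f,g$ *equivalent* if $f\preceq g\preceq f$. Up to equivalence, both functions depend only on the group. A function is *superadditive* if $f(m+n)\ge f(m)+f(n)$.

Turing machines are multi-tape and, unless stated otherwise, nondeterministic. For an accepted word $u$, let $\operatorname{time}(u)$ be the length of a shortest accepting computation. The *time function* $T(n)$ is the maximum of $n$ and of the numbers $\operatorname{time}(u)$ with $|u|\le n$.

Sapir, Birget and Rips [SBR, Theorem 1.3] simulated every machine for which $T^4$ is superadditive in a group with Dehn function $T^4$ and isodiametric function $T^3$. Later work, described in Section 2, lowered the bound on the Dehn function to $T^{2+\varepsilon}$, without a matching lower bound. Our main result is the following.

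**Theorem 1.1.** *Let $L\subseteq X^+$ be the language of a Turing machine with time function $T(n)$. There are a finitely presented group $G=\langle A\rangle$ and an injective map $K:X^+\to(A\cup A^{-1})^+$ with the following properties.*

1. *$K(u)=1$ in $G$ exactly when $u\in L$. The word $K(u)$ has length $O(|u|)$ and is computable in deterministic time $O(|u|)$.*
2. *The smallest isodiametric function of $G$ is equivalent to $T(n)$.*
3. *The Dehn function $d$ of $G$ satisfies*
$$T(n)^2\ \preceq\ d(n)\ \preceq\ n^2\max_{1\le m\le n}\big(T(m)/m\big)^2 .$$
4. *The function $d$ is equivalent to $T^2$ in each of two cases:*
   - *(a) $T$ is equivalent to a superadditive function;*
   - *(b) $T^2$ is equivalent to a superadditive function and $n^3\preceq T^2$.*

The square of a time function is equivalent to a time function, since a machine can count its steps and then idle. So case (b) yields all the Dehn functions of [SBR, Theorem 1.3].

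The *isoperimetric spectrum* is the set of $\alpha\ge1$ for which $n^\alpha$ is equivalent to the Dehn function of a finitely presented group. Call $\alpha>0$ *$\Sigma_2$-approximable* if there are an integer $b$ and a polynomial-time predicate $\Phi$ such that the numbers
$$a_m=\max\{k\le b2^m:\ \exists y\ \forall z\ \Phi(m,k,y,z)\}$$
satisfy $|\alpha-a_m/2^m|=O(2^{-m})$. Here $y$ and $z$ range over binary words of length $2^{b2^m}$, and $\max\emptyset=0$.

**Theorem 1.2.** *The isoperimetric spectrum consists of $1$ and the $\Sigma_2$-approximable numbers $\alpha\ge2$.*

Theorem 1.1 is sharp in the following sense.

**Corollary 1.1.** *There is a language $L$, accepted in time $T(n)=O(n)$, for which some finitely presented group with property 1 has quadratic Dehn function, and none has Dehn function $o(n^2)$.*

**Proof.** By [PPST], some language $L$ is accepted in nondeterministic, but not in deterministic, linear time. Theorem 1.1 gives the quadratic group. A group with Dehn function $o(n^2)$ is hyperbolic [Bow], so its word problem is solvable in deterministic linear time [H]. By property 1, $L$ would then be decidable in linear time. $\Box$

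Dani and Riley [DR] used the groups of [SBR] to realize $2^{T(n)^3}$ as a distortion function in a hyperbolic group. The cube can now be removed.

**Corollary 1.2.** *If $T$ is a superadditive time function and $T(n)/n\to\infty$, then some hyperbolic group has a finitely generated normal subgroup whose distortion is equivalent to $2^{T(n)}$.*

**Proof.** Let an infinite finitely presented group have smallest isodiametric function $D$, and let it admit fillings with area at most $f(n)$ and diameter at most $g(n)$ simultaneously. By [DR, Theorem 1.3], there is a subgroup of the required kind with distortion between $K_1^{D(n)-n/2}$ and $(f(n)+n)K_2^{g(n)}$, where $K_1,K_2>1$. Apply this to $G$, taking $f$ and $g$ from Proposition 9.1. By superadditivity, both bounds are equivalent to $2^{T(n)}$. $\Box$

The paper is organized as follows. Section 3 expresses acceptance by equations in free groups whose unknown is a positive word. The main difficulty is to test positivity in linear time. Section 4 does this with a finite automaton that preserves the signs of letters and acts transitively on positive words of each length. Section 5 defines the group. Sections 6 and 7 treat diagrams without hubs, and Sections 8 and 9 remove the hubs. Section 10 obtains the lower bounds from small cancellation theory. The last two sections prove the theorems.

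Throughout, $C$ and the constants in $O(\cdot)$ depend only on the machine, and $O(\cdot)$ denotes an upper bound.

## 2. History

$S$-machines were introduced in [SBR], where they emulate a Turing machine in time $T^3$. Chornomaz and Wagner [CW] reduced the time to $T^{1+\varepsilon}$. For superadditive $T^2$, they deduced the upper bounds $T^{2+\varepsilon}+n^4$ for the Dehn function and $T^{1+\varepsilon}+n^2$ for the isodiametric function.

The closest result to ours is due to Gillis and Wagner [GW]. From an $S$-machine with superadditive time function $f$, they construct a group with Dehn function $f^2$. Together with [CW], this gives the upper bound $T^{2+\varepsilon}$ for superadditive $T$. We avoid the $\varepsilon$ by enlarging the class of machines. We do not decide whether ordinary $S$-machines admit a linear-time emulation.

Brady and Bridson [BB] showed that the spectrum is dense in $[2,\infty)$. It contains every $\alpha\ge2$ computable to $m$ digits in time $2^{O(2^m)}$. This is due to [SBR] for $\alpha\ge4$ and to Ol'shanskii [O] in general; see [S] for this formulation. Sapir [S] proved the converse assuming $\mathbf P=\mathbf{NP}$. He also recorded Jeřábek's observation that a collapse of the second level of the exponential hierarchy would suffice, which is close to the "only if" half of Theorem 1.2. The new half is that all $\Sigma_2$-approximable exponents occur.

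Several of our tools come from earlier work.

- The mirror-symmetric hub, the graph of discs, and the idea of shortening a path by a reflection are from [SBR].
- Sectors recording the history, the treatment of periodic histories, and the replacement of a wide trapezium by two discs follow Ol'shanskii and Sapir [OS, O].
- Machines whose rules apply isomorphisms to tape words occur in Wagner's work [W].
- Lemma 3.1 is a form of Kambites' padding argument [K].
- The automaton of Section 4 is a bireversible lamplighter automaton of the kind studied in [BDR, SS]. The relation between such automata and square complexes is explained in [GM].

## 3. Turing Machines

Consider a sequence of operations on a stack, and let $\sharp$ be a new letter. An *encoding* of the sequence is obtained by replacing each "push $y$" by $y\sharp$, replacing each "pop $y$" by $\sharp^{-j}y^{-1}\sharp$, and appending $\sharp^{-j}$. The exponents $j\ge0$ are chosen independently.

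**Lemma 3.1.** *The sequence can be executed from the empty stack to the empty stack if and only if one of its encodings is freely trivial. In a trivial encoding, the number of letters $\sharp^{-1}$ equals the number of operations.*

**Proof.** If the sequence is executable, choose each $j$ so as to erase the letters $\sharp$ at the end of the current reduced word.

Conversely, pair the letters of a trivial encoding according to a free reduction. Suppose that in some pair the negative letter comes first, and take an innermost such pair. If it is $y^{-1},y$, then the letter $\sharp$ preceding $y$ is paired with an earlier letter inside this pair. If it is $\sharp^{-1},\sharp$, then the letter following $\sharp^{-1}$ is negative and is paired with a later letter inside this pair. Both are impossible. So the pushes and pops form a correct bracket sequence.

The last assertion follows from the exponent sum of $\sharp$. $\Box$

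Fix a Turing machine $M$ accepting $L$.

**Lemma 3.2.** *There is a finite directed graph without loops, with an edge set $E$ of odd prime cardinality, a vertex $v_0$, and a vertex $v_1\ne v_0$ without outgoing edges. There are also homomorphisms $e:F(E)\to F(X)$, with $e(E)\subseteq X\cup\{1\}$, and $f_1,\dots,f_r$ from $F(E)$ to free groups, such that the following holds.*

*Call a directed path $c$ from $v_0$ to $v_1$ with $f_1(c)=\dots=f_r(c)=1$ a* certificate *for $e(c)$. Then $u$ has a certificate if and only if $u\in L$, and a shortest one has length between $\operatorname{time}(u)$ and $C(\operatorname{time}(u)+|u|)$.*

**Proof.** Replace every tape by two stacks with bottom markers. Consider a program which pushes the markers, guesses a nonempty input letter by letter, simulates $M$, and empties all stacks after acceptance. Take its flow chart, with at most one stack operation on each edge. Let $e$ record the guessed letters. Let $f_i$ be $y\sharp$ on edges pushing $y$ on stack $i$, be $y^{-1}\sharp$ on edges popping $y$ from it, and be $1$ elsewhere.

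Just before each pop from stack $i$, insert a new vertex carrying a directed cycle of length two on which $f_i$ reads $\sharp^{-1}$. Insert a vertex with such cycles for all $i$ just before $v_1$. Subdivide any loops, and duplicate edges until their number is an odd prime. Lemma 3.1 finishes the proof. $\Box$

Let $\iota(a)$ and $\tau(a)$ be the initial and terminal vertices of $a\in E$. Regard $\iota,\tau$ as homomorphisms to the free group on the vertices other than $v_1$, with $v_1$ read as $1$.

**Lemma 3.3.** *Suppose all letters of $c\in F(E)$ have the same sign. Then $\iota(c)=v_0\tau(c)$ if and only if $c$ is a directed path from $v_0$ to $v_1$.*

**Proof.** Assume the equation. Exponent sums show that $c=a_1\cdots a_m$ is positive and that exactly one letter $a_j$ ends at $v_1$. Comparing letters gives $\iota(a_1)=v_0$, then $\iota(a_{i+1})=\tau(a_i)$ for $i<j$, and $\iota(a_i)=\tau(a_i)$ for $i>j$. There are no loops, so $j=m$. The converse is clear. $\Box$

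## 4. $S$-machines

**The automaton.** Identify $E$ with a field of odd prime order, so that $0$ is now a letter. Let $\bar E$ be a copy of $E$. Form a graph with vertex set $E$. For all $s,a\in E$, draw an edge from $s$ to $s-a$ with *input* $a$ and *output* $a+s$, and a parallel edge with barred input and output. Since $2$ is invertible, either label together with either endpoint determines the edge. So both labelings make the graph a covering of a bouquet of circles.

For $w\in F(E\sqcup\bar E)$, let $\psi_s(w)$ be the output of the path from $s$ with input $w$. This is a bijection on reduced words which preserves the length and the sign of each letter. It restricts to a homomorphism on the finitely generated subgroup $D(s)$ of inputs of closed paths at $s$. For $v\in F(E)$ we have
$$\bar vv^{-1}\in D(s),\qquad \psi_s(\bar vv^{-1})=\overline{\psi_s(v)}\,\psi_s(v)^{-1}.\tag{1}$$

**Lemma 4.1.** *(The automaton reaches all positive words in linear time.) Every positive word of length $m$ over $E$ equals $\psi_{s_1}\circ\dots\circ\psi_{s_m}(0^m)$ for some $s_1,\dots,s_m\in E$.*

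**Proof.** Identify $a_0\cdots a_{m-1}$ with $a(x)=\sum a_ix^i\in E[x]/(x^m)$. The letter $a_i$ is read at the vertex $s-\sum_{j<i}a_j$. Hence
$$\psi_s(a)=\gamma a+\frac{s}{1-x},\qquad \gamma=1-\frac{x}{1-x}.$$
The word in the statement is therefore $(1-x)^{-1}\sum_k s_k\gamma^{k-1}$. Since $\gamma-1$ is $x$ times a unit, $1,\gamma,\dots,\gamma^{m-1}$ is a basis of $E[x]/(x^m)$. $\Box$

**Machines.** The hardware is a finite graph $\mathcal Y$ whose vertices, called *sectors*, are arranged in a cycle. Each sector carries a loop, called an *$a$-edge*, for each letter of its tape alphabet. Adjacent sectors are joined by a *head*, which consists of five parallel *$q$-edges*, one for each *phase* $1,\dots,5$. We identify reduced paths with elements of the fundamental groupoid of $\mathcal Y$. The *base* of a reduced path is the sequence of heads it traverses. Between two successive $q$-edges the base either *crosses* a sector or *turns* in it.

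A *positive rule* $\theta$ has an initial and a final phase. To each sector $i$ it assigns:

- a finitely generated subgroup $D_i$ of the free group on the tape alphabet;
- a length-preserving embedding $\varphi_i$ of $D_i$ in this free group;
- two tape words $\lambda_i,\rho_i$.

The sector is *locked* by $\theta$ if $D_i=1$, and *open* otherwise.

Let $\mathcal D_\theta$ be the groupoid freely generated by the $q$-edges of the initial phase and fixed free bases of the $D_i$. Define $\varphi_\theta$ on $\mathcal D_\theta$ as follows. It equals $\varphi_i$ on $D_i$, and it sends the edge $q$ from $i$ to $i+1$ to $\rho_iq'\lambda_{i+1}$, where $q'$ is the parallel edge of the final phase. Thus the word $w$ in a crossed sector becomes $\lambda_i\varphi_i(w)\rho_i$.

The map $\varphi_\theta$ preserves bases and is injective. A reduced path in $\mathcal D_\theta$ cannot turn in a locked sector. Let $\mathcal D_{\theta^{-1}}$ be the image of $\varphi_\theta$, and put $\varphi_{\theta^{-1}}=\varphi_\theta^{-1}$.

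If $U\in\mathcal D_\theta$ begins and ends with $q$-edges, let $U\cdot\theta$ be $\varphi_\theta(U)$ with its initial and final $a$-edges removed. The rule $\theta^{-1}$ acts by the inverse partial map. A *computation* is a sequence of applications of rules. It is *reduced* if its *history*, the word formed by these rules, is reduced. One application changes each tape word by $O(1)$ in length.

**The machine simulating $M$.** A *buffer* $B$ is a sequence of four sectors $A_2A_3A_4A_5$, called *recorders*. A *block* is the sequence of sectors
$$B\ P\ B\ J\ B\ S_1\ B\ \cdots\ S_r\ B\ |\ I\ B\ |\ R\ B .$$
The cycle consists of $14$ blocks, each the mirror image of the preceding one. Let $t_j$ be the head just before the $j$-th block. The heads $t_j$ and the heads marked $|$ are *idle*: the factors $\lambda,\rho$ at them are always trivial. All other heads are *active*. Let $\ell$ be the total number of heads.

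We define the rules on the first block and extend them so that they commute with the reflections of $\mathcal Y$ in the heads $t_j$.

Put $\mathcal Z=E\times E$. The recorders have alphabet $\mathcal Z\sqcup\bar{\mathcal Z}$, and $P$ has alphabet $E\sqcup\bar E$. The sectors $I$ and $R$ have alphabet $X$. The free groups of $J$ and $S_i$ are the targets of $\iota$ and $f_i$.

For each phase $k$ and each $z=(a,s)\in\mathcal Z$ there is a *working rule*, with initial and final phase $k$. It acts on every $A_{k+1}$ (if $k\le4$) by $w\mapsto\bar zwz$, and on every $A_k$ (if $k\ge2$) by $w\mapsto\bar z^{-1}wz^{-1}$. A factor at an idle head is omitted. The images of $w$ in the other sectors are as follows.

| phase | $P$ | $J$ | $S_i$ | $I$ | $R$ |
|---|---|---|---|---|---|
| 1 | – | – | – | – | – |
| 2 | $\bar0\,w\,0^{-1}$ | – | – | – | $w\,e(a)$ |
| 3 | $\psi_s(w)$, for $w\in D(s)$ | – | – | – | $w$ |
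| 4 | $\bar a^{-1}wa$ | $\iota(a)^{-1}w\,\tau(a)$ | $w\,f_i(a)$ | $w\,e(a)$ | $w$ |
| 5 | – | – | – | $w$ | $w$ |

Sectors marked with a dash, and the remaining recorders, are locked.

For $k=2,\dots,5$ there is also a *transition* $\chi_k$ from phase $k-1$ to phase $k$. It acts identically on the following sectors and locks all the others:
$$\chi_2:\ A_2;\qquad \chi_3:\ A_3,P,R;\qquad\chi_4:\ A_4,P,R;\qquad\chi_5:\ A_5,I,R.$$
The subgroup of $\chi_3$ in $P$ is $\langle0,\bar0\rangle$, and $\chi_4$ writes $v_0$ in the empty sector $J$. Every other subgroup not specified for an open sector is the whole free group.

A *configuration* $W$ is a reduced path from the first to the last sector of the first block which traverses each head of that block once, all in the same phase. Rules act on $W$ as on $t_1Wt_2$, so $W\cdot\theta=\varphi_\theta(W)$. Reflections extend $W$ to a closed path around the cycle,
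$$K(W)=t_1W_1t_2W_2\cdots t_{14}W_{14},\qquad W_1=W,$$
where the edges $t_j$ have the phase of $W$.

Let $W_0$ be the configuration of phase $1$ with all sectors empty. Let $W(u)$ be the configuration of phase $5$ with $u$ in $I$ and in $R$ and all other sectors empty. Call $W$ *accepted* if a computation joins it to $W_0$, and let $\operatorname{dist}(W)$ be the least length of such a computation. Let $r(W)$ be the exponent sum of the word in $R$.

We regard a history within one phase as a word $Z\in F(\mathcal Z)$, and write $Z^*$ for $Z$ read backwards. Let $Z\mapsto c(Z)$ and $Z\mapsto\psi_Z$ be the homomorphisms extending $(a,s)\mapsto a$ and $(a,s)\mapsto\psi_s$. The word which $Z$ writes on an empty recorder is erased in the next phase by the history $Z^*$, and by no other reduced history. Put
$$V(Z)=W_0\cdot Z^*\chi_2Z .$$
In $V(Z)$ the sector $R$ contains $e(c(Z))$, and $P$ contains $\bar0^m0^{-m}$, where $m$ is the exponent sum of $Z$.

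**Lemma 4.2.** *(The middle phases verify a certificate.) Let a reduced history $\chi_3h\chi_4Z\chi_5$ take a configuration $V$ to $V'$, and put $c=c(Z)$.*

1. *We have $V=V(Z)$ if $V$ was reached by $\chi_2$ followed by rules of phase $2$. The same holds if $V'$ is obtained from some $W(u)$ by rules of phase $5$.*
2. *If $V=V(Z)$, then $c$ is a certificate and $V'\cdot Z^*=W(e(c))$. Every certificate arises in this way with $|Z|=|c|$.*

**Proof.** The recorders $A_4$ force $h=Z^*$. So in $V$ the recorders $A_3$ contain what $Z$ writes. In the first case of 1, the history of phase $2$ is therefore $Z$, and $V=V(Z)$.

In the second case, the sector $I$ gives $u=e(c)$, and $R$ contains $u$. Since $P$ is empty at $\chi_5$, it contains $\bar cc^{-1}$ at $\chi_4$. By (1) it contains $\bar vv^{-1}$ at $\chi_3$, where $v=\psi_Z^{-1}(c)$. The word $v$ has exponent sum $m$, and it is a power of $0$ by the definition of $\chi_3$. So $v=0^m$ and $V=V(Z)$.

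If $V=V(Z)$, then $P$ gives $c=\psi_Z(0^m)$, so all letters of $c$ have the same sign. The sectors $J$ and $S_i$ give $\iota(c)=v_0\tau(c)$ and $f_i(c)=1$. By Lemma 3.3, $c$ is a certificate. Clearly $V'\cdot Z^*=W(e(c))$. Conversely, for a certificate $a_1\cdots a_m$, take $Z=(a_1,s_1)\cdots(a_m,s_m)$ with the $s_i$ from Lemma 4.1. $\Box$

The transitions divide a history into *steps*, possibly empty. An adjacent transition *pins* a step if the base crosses a recorder that is locked by this transition and open in the phase of the step. In a reduced computation, that recorder contains at least $j$ letters at distance $j$ from the transition, as long as the step lasts. This gives two facts.

- **(P1)** A pinned step does not lie between mutually inverse transitions.
- **(P2)** The length of a pinned step is at most the length of the word at its other end.

If the base crosses recorders of all four types, then every step of phase $2$, $3$ or $4$ is pinned by each adjacent transition. The sequence of phases can then change direction only at $1$ and $5$.

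**Proposition 4.1.** *(The machine simulates $M$ in linear time.)*

1. *$W(u)$ is accepted if and only if $u\in L$. In this case $\operatorname{dist}(W(u))=O(T(|u|))$, and every computation joining $W(u)$ to $W_0$ contains a configuration with at least $\operatorname{time}(u)$ tape letters.*
2. *If $W$ is accepted, then $\operatorname{dist}(W)=O(|W|+T(|r(W)|))$. If moreover $W$ has phase $1$ or $2$, then $\operatorname{dist}(W)=O(|W|)$.*

**Proof.** A reduced computation from $W_0$ enters phase $1$ or $5$ only after a monotone passage through phases $2,3,4$. By Lemma 4.2, each accepted configuration of phase $1$ is obtained from $W_0$ by rules of phase $1$. Likewise, each one of phase $5$ is obtained from some $W(u)$, $u\in L$, by rules of phase $5$.

In a reduced computation from $W_0$ to $W(u)$, the last passage gives a certificate $c(Z)$ for $u$, and a recorder holds at least $|Z|\ge\operatorname{time}(u)$ letters. Reducing a computation creates no new configurations. Conversely, a certificate $c$ gives a computation of length $5|c|+4$. This proves 1.

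For 2, follow a reduced computation from $W_0$ to $W$, starting at its last visit to phase $1$ or $5$. We see that $W$ is obtained from $W_0$, or from some $W(u)$ with $u\in L$, by at most four steps with monotone phases. Each of these steps writes on a recorder that is empty at its beginning. Applying (P2) backwards from $W$ shows that their total length is $O(|W|)$.

This settles the case of $W_0$. If the start is $W(u)$ and $W$ has phase at least $3$, then $r(W)=|u|$ and we use 1. If $W$ has phase $2$, Lemma 4.2 shows that the computation passes through some $V(Z)$ with $|Z|=O(|W|)$, and $\operatorname{dist}(V(Z))\le2|Z|+1$. $\Box$

A *disc word* is a subpath of a power of $K(W)^{\pm1}$, with $W$ accepted, which begins and ends with $q$-edges and contains at least two $t$-edges. A disc word contains a whole block, so rules take disc words to disc words.

**Proposition 4.2.** *(Computations with long bases.) Let $U_0\to\dots\to U_m$ be a reduced computation whose base consists of $2\ell$ heads. Let $w_j$ be the tape word between the two middle $q$-edges of $U_j$. Then either all $U_j$ are disc words, or*
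$$|w_j|\le C(|U_0|+|U_m|)\quad\text{for all }j.\tag2$$

**Proof.** If both middle heads are idle, $|w_j|$ is constant. So assume that one of them is active.

*Case 1: there are no transitions.* If nothing is written in the middle sector, $|w_j|$ is again constant. This includes the sector $P$ in phase $3$. Otherwise $w_j=x_j^{-1}w_0y_j$, where $x_j$ and $y_j$ are the images of the first $j$ rules under two homomorphisms. Thus $|w_j|$ is the distance between $x_j$ and $w_0y_j$ in a Cayley tree.

If the middle sector is a recorder, each of these points is fixed or moves along a geodesic with unit speed. Their distance is a convex function of $j$, and (2) follows.

If it is not a recorder, follow the base through the active head into a buffer. The base cannot turn in locked sectors, so it enters an open recorder through an active head. If it crosses this recorder, projection to the alphabet written by that head gives $m\le|U_0|+|U_m|$, and (2) follows.

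Suppose that it turns there. The word in the recorder is then $v_j=g_j^{-1}v_0g_j$, where $v_0\ne1$ and $g_j$ moves along a geodesic labeled by a copy of the history. The length $|v_j|$ is the translation length of $v_0$ plus twice the distance from $g_j$ to the axis of $v_0$. So after deleting a prefix of length at most $|v_0|$ and a suffix of length at most $|v_0|+|v_m|$, the history becomes a power $\omega^k$ with $|\omega|\le|v_0|$.

Along this power the middle word takes the values $x^{-i}wy^i$, $0\le i\le k$, where $|x|,|y|=O(|\omega|)$. The points $x^i$ stay within $|x|$ of a geodesic traversed at constant speed, and similarly for $wy^i$. So $|x^{-i}wy^i|$ is within $O(|\omega|)$ of a convex function of $i$. This gives (2).

*Case 2: both $\chi_2$ and $\chi_3$ occur.* The history contains a subword $(\chi_2Z\chi_3)^{\pm1}$. Every sector is locked by $\chi_2$ or $\chi_3$, so the base never turns. At $\chi_2$ only the sectors $A_2$ can be nonempty, and $Z$ erases them. Hence the word of phase $1$ at this transition is a subpath of a power of $K(W_0\cdot Z^*)^{\pm1}$. So all $U_j$ are disc words.

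*Case 3: the remaining histories.* We show that a single step remains after removing a bounded number of pinned first or last steps, together with their transitions. By (P2), each removal multiplies $|U_0|+|U_m|$ by at most a constant, and the removed words satisfy (2). Case 1 then applies.

Suppose that two different transitions occur. Then they are among $\chi_3,\chi_4,\chi_5$, and the base can turn only in sectors $P$ and $R$. Any two such sectors are separated by a buffer, so the base crosses a whole buffer. By (P1), there are at most seven steps, and at most one has phase $5$. All other steps are pinned by their adjacent transitions, as required.

Suppose that only $\chi_k^{\pm1}$ occurs. Our active head lies on an arc of the cycle between two successive sectors open for $\chi_k$. The base traverses this whole arc, and one end of the arc is a sector $A_k$. We claim that the arc crosses $A_{k-1}$ or $A_{k+1}$.

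This is clear if the sector following that $A_k$ on the arc lies in the same buffer. Otherwise $k$ is $2$ or $5$. If the following sector were open, the arc would be a single idle head, by the definition of a block. So it is locked, and the arc enters another buffer from the opposite end and crosses the other three recorders. This proves the claim.

Therefore all steps of one of the phases $k-1$, $k$ are pinned. By (P1), each of them is first or last. Removing them leaves one step. $\Box$

## 5. The Group Presentation

Let $\Theta$ be the set of positive rules. At each sector add a loop, called a *$\theta$-edge*, for every $\theta\in\Theta$. For every free generator $x$ of $\mathcal D_\theta$, attach a cell expressing the relation
$$\theta^{-1}x\,\theta=\varphi_\theta(x).$$
Call the resulting finite complex $\mathcal X_0$. Attach one more cell, the *hub*, along $K(W_0)$, and call the result $\mathcal X$. We put $G=\pi_1(\mathcal X)$.

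Collapsing a maximal tree of $q$-edges gives a finite presentation of $G$. Its Dehn and isodiametric functions are equivalent to those of $\mathcal X$, so we work with paths and diagrams in $\mathcal X$. *Area* of a closed path always means area in $\mathcal X$. Paths are *equal in $\mathcal X_0$* if they are homotopic there relative to their endpoints.

An element of $F(\Theta)$ can be read at any sector, which will be clear from the context. Deleting all $a$-edges and $q$-edges defines a homomorphism $\pi$ from the fundamental groupoid to $F(\Theta)$. The reflections extend to $\mathcal X_0$ and preserve the labels of $\theta$-edges. We write $|p|_a$, $|p|_q$, $|p|_\theta$ for the numbers of edges of each kind in a path $p$.

**Lemma 5.1.** *If $W$ is accepted and $m=\operatorname{dist}(W)+1$, then $K(W)$ bounds a diagram of area $O(m^2)$ and diameter $O(m)$. In particular, its area is $O(T(|W|)^2)$.*

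**Proof.** A shortest computation gives $m-1$ concentric annuli around the hub. Its configurations have length $O(m)$. Finitely generated subgroups of free groups are undistorted, so each annulus has $O(m)$ cells. Each vertex is within $O(1)$ of the next annulus or of the hub. The last assertion follows from Proposition 4.1. $\Box$

## 6. Forbidden Bands and Annuli

Every cell of $\mathcal X_0$ has two $\theta$-edges, and has either no $q$-edges or two $q$-edges of the same head. Chains of cells glued along these edges are *$\theta$-bands* and *$q$-bands*. Bands are maximal unless stated otherwise, and closed bands are *annuli*. As usual, we use $0$-refinement when cutting diagrams along paths. A diagram over $\mathcal X_0$ is *minimal* if it has the fewest cells for its boundary label.

**Lemma 6.1.** *In a minimal diagram over $\mathcal X_0$:*

1. *the generators of $\mathcal D_\theta$ along a $\theta$-band, and the rules along a $q$-band, form reduced words;*
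2. *a $\theta$-band and a $q$-band have at most one common cell;*
3. *there are no annuli.*

**Proof.** A cancellation in 1 would give two adjacent mirror cells.

If a $\theta$-band crosses a $q$-band twice, the two bands bound a bigon. As $\theta$-bands do not cross each other, an innermost such bigon has its corner cells adjacent on the $q$-band. These cells carry mutually inverse rules, contrary to 1. This proves 2 and excludes $q$-annuli.

An innermost $\theta$-annulus encloses no cells, so its inner label is freely trivial. This contradicts 1 and the injectivity of $\varphi_\theta$. $\Box$

In particular, paths in $\mathcal Y$ which are equal in $\mathcal X_0$ are freely equal.

**Lemma 6.2.** *If a reduced tape word $v$ equals a path $p$ in $\mathcal X_0$, then $|v|\le C|p|$.*

**Proof.** Take a minimal diagram for $pv^{-1}$. All its $q$-bands have both ends on $p$. Consider those which are not separated from $v$ by another $q$-band. They cut off disjoint subpaths of $p$. By Lemma 6.1, each has no more cells than there are $\theta$-edges in its subpath. Cutting them off leaves a diagram without $q$-edges for $p'v^{-1}$, where $|p'|=O(|p|)$.

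If $p'$ has $\theta$-edges, some $\theta$-band joins the ends of a subpath $\theta^{-1}y\theta$ of $p'$, where $\theta\in\Theta^{\pm1}$ and $y$ is a tape word. Cut this band off, replacing the subpath by the reduced form of $\varphi_\theta(y)$. The maps $\varphi_i$ preserve length, so $|p'|_a$ does not increase. Repeating this, we reach a word freely equal to $v$. $\Box$

## 7. Diagrams Without Hubs

Let $\Delta$ be a minimal diagram over $\mathcal X_0$ with boundary label $w$ of length $n$. It has at most $n$ $\theta$-bands, and each $q$-band has at most $n$ cells. The cells shared with $q$-bands divide each $\theta$-band into *segments*. By Lemma 6.1, the number of cells in a segment is at most a constant times the reduced length of the tape word on either of its sides.

**Lemma 7.1.** *The diagram $\Delta$ has $O((1+|w|_q)n^2)$ cells and diameter $O(n)$.*

**Proof.** The ends of a segment are joined by a path along at most two $q$-bands and the boundary. By Lemma 6.2, the segment has $O(n)$ cells. A $\theta$-band has at most $1+|w|_q$ segments. From any cell one reaches the boundary along a segment and a $q$-band. $\Box$

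Put $\mu(n)=\max_{1\le m\le n}(T(m)/m)^2$. This function is nondecreasing and at least $1$.

**Proposition 7.1.** *A closed path of length $n$ which is trivial in $\mathcal X_0$ has area $O(n^2\mu(Cn))$ in $\mathcal X$.*

**Proof.** For two $q$-bands $Q,Q'$ of $\Delta$, let $n(Q,Q')$ be the number of edges on the two boundary arcs between them, including their own ends.

The $\theta$-bands crossing both $Q$ and $Q'$ are consecutive along $Q$. Their parts from $Q$ to $Q'$ are the *rows* of a *trapezium*. There are no cells between successive rows, and each row crosses $Q$, $Q'$ and exactly the $q$-bands that separate them. So the trapezium represents a reduced computation.

Consider a tape word in the first or last word of this computation. Its ends can be joined to the boundary along the parts of two $q$-bands lying outside the trapezium. A $\theta$-band crossing these parts does not cross both $Q$ and $Q'$, so it has an end on one of our two arcs. Lemma 6.2 now shows that, if the base has at most $2\ell$ heads,
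$$\text{the first and last words have length }O(n(Q,Q')).\tag3$$

A *ring* is the part strictly between $Q$ and $Q'$ of a trapezium whose words are $(K(W)t_1)^{\pm1}$ with $W$ accepted. Distinct rings have no common cells, because $Q$ and $Q'$ are the nearest $t_1$-bands on the two sides along any row.

*Claim. Every $\theta$-band has $O(n)$ cells outside the rings.*

Let the band cross the $q$-bands $Q_1,\dots,Q_k$ in this order. If $k=0$, use Lemma 6.2. Otherwise put $n_i=n(Q_i,Q_{i+1})$ for $0<i<k$, and let $n_0$ and $n_k$ count the boundary edges beyond $Q_1$ and $Q_k$. Then $\sum n_i\le2n$. Number the segments $0,\dots,k$, and put $N_i=\sum_{|j-i|\le\ell}n_j$. Since $\sum N_i=O(n)$, it suffices to show that segment $i$ has $O(N_i)$ cells or lies in a ring.

If $i<\ell$ or $i>k-\ell$, then every $\theta$-band crossing a $q$-band adjacent to this segment has an end on the arcs counted by $N_i$. So these $q$-bands have at most $N_i$ cells, and Lemma 6.2 applies. Otherwise apply Proposition 4.2 to the trapezium between $Q_{i-\ell+1}$ and $Q_{i+\ell}$. Either (2) and (3) give the bound $O(N_i)$, or its words are disc words. In the latter case there is an edge of $t_1$ on each side of the segment, so the segment lies in a ring. The claim is proved.

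It remains to treat the rings. Consider a ring with $m$ rows, and put $b=n(Q,Q')$. The numbers $b$ of the rings met by one $\theta$-band add up to at most $2n$. Hence
$$\sum_{\text{rings}}mb\le2n^2.\tag4$$

If $m\le b$, then by (3) the ring has $O(m(b+m))=O(mb)$ cells. Suppose that $m>b$. The two sides of the ring carry the same word from $F(\Theta)$. So its boundary can be filled by a $t_1$-band of length $m$ and diagrams for $K(W)$ and $K(W')$, where $W$ and $W'$ are the first and last configurations. By (3) and Lemma 5.1, this filling has area
$$O(m+T(Cb)^2)=O(m+b^2\mu(Cn))=O(mb\,\mu(Cn)).$$
Make these replacements and use the claim and (4). $\Box$

## 8. Computational Discs

Let $|p|_2$ be the number of $\theta$-edges of $p$ labeled by working rules of phase $2$.

**Lemma 8.1.** *Let $W$ be a configuration, let $h,h'\in F(\Theta)$, and suppose that $p=h^{-1}W_jh'$ in $\mathcal X_0$. Then there is $g\in F(\Theta)$ such that $W\cdot g$ is defined and:*

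1. *$g=h\,\pi(p_0)$ for an initial subpath $p_0$ of $p$;*
2. *$|g^{-1}h|+|g^{-1}h'|\le|p|_\theta$ and $|W\cdot g|=O(|p|)$;*
3. *$|r(W\cdot g)|\le|p|_a+C|p|_2$.*

**Proof.** Take a minimal diagram for the equality, with $h$ and $h'$ reduced. No $\theta$-band has both ends on $h$, since an innermost one would join adjacent inverse letters. The same holds for $h'$. The bands joining $h$ to $h'$ occupy a common prefix $g$ of these words and represent a computation from $W$ to $W\cdot g$. All other letters of $h$ and $h'$ are joined to $p$.

This gives the first inequality in 2. It also gives 1: either $g=h$, or a side of the next band from $h$ joins the end of $g$ to $p$ and has no $\theta$-edges.

Now $(W\cdot g)_j$ equals $y=(g^{-1}h)\,p\,(g^{-1}h')^{-1}$ in $\mathcal X_0$, where $|y|\le2|p|$, $|y|_a=|p|_a$ and $|y|_2\le2|p|_2$. In a minimal diagram for this equality, the $q$-bands starting on $(W\cdot g)_j$ end on $y$, because a configuration traverses each head only once. They have at most $|y|$ cells. By Lemma 6.2, every tape word of $W\cdot g$ has length $O(|p|)$.

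For 3, fold $\mathcal X_0$ onto its part over a single block, identifying the blocks by reflections and collapsing the $t$-edges. Take a diagram for the folded equality. The exponent sum of the $R$-letters on its boundary is the sum of the contributions of its cells. Only cells of phase $2$ at the active head of $R$ contribute.

This head separates the block, so a $\theta$-band crosses it in alternating directions. Hence a $\theta$-annulus contributes $0$, and each of the at most $|y|_2$ other bands of phase $2$ contributes $O(1)$. $\Box$

We now allow, besides the cells of $\mathcal X_0$, a cell with boundary $K(W)$ for every accepted $W$. These cells are called *discs*. Every path trivial in $\mathcal X$ bounds such a diagram. Let $\Delta$ be one with the least possible number of discs.

The fourteen $t$-bands starting on a disc are its *spokes*. A spoke is *outer* if it ends on $\partial\Delta$. Otherwise it ends on another disc, because each head occurs only once in $K(W)$.

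Two consecutive outer spokes of a disc cut off a boundary arc, called a *gap*. The gap is *clean* if the region between these spokes has no discs. A clean gap equals $h^{-1}W_jh'$ in $\mathcal X_0$, where $h$ and $h'$ are the histories of the spokes.

**Lemma 8.2.** *Two discs of $\Delta$ cannot be joined by two consecutive spokes with no discs between them.*

**Proof.** Let the discs have labels $K(W)$ and $K(W')$. The region between the spokes gives $W'_j=h^{-1}W_jh'$ in $\mathcal X_0$. By Lemma 8.1, $h=h'$ and $W'=W\cdot h$. So $h$ conjugates the corresponding cyclic shift of $K(W)$ to that of $K(W')$ in $\mathcal X_0$. The union of the two discs and one spoke can therefore be refilled without discs, a contradiction. $\Box$

Call a path $t_1'p_1t_2'p_2\cdots p_{10}t_{11}'$ a *fan* if the $t'_j$ are $t$-edges and, after renumbering the blocks cyclically in one of the two directions,
$$t_j'=h_j^{-1}t_jh_j,\qquad p_j=h_j^{-1}W_jh_{j+1}\qquad\text{in }\mathcal X_0\tag5$$
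for some accepted $W$ and some $h_1,\dots,h_{11}\in F(\Theta)$. Eleven consecutive outer spokes with clean gaps produce a fan on $\partial\Delta$.

**Lemma 8.3.** *Suppose that $\Delta$ has a disc.*

1. *The boundary path of $\Delta$, read from any vertex, contains a fan.*
2. *If the boundary is a product of three paths without fans, then every disc has a clean gap.*

**Proof.** Let $\Gamma$ be the plane graph whose vertices are the discs and whose edges are the spokes joining them. Take a component with no other component in its bounded faces. By Lemma 8.2 it has no bounded faces of degree $2$. By Euler's formula it has a vertex of degree at most $5$, and hence an outer spoke. It follows that no component lies in a bounded face of another. So every component has an outer spoke and no bounded faces of degree $2$.

Consider a component with $V\ge2$ discs. For each disc, let $i$ be its degree in $\Gamma$, and let $f\le i$ be the number of maximal runs of consecutive outer spokes. Join the disc to a point outside $\Delta$ by one edge for each run. The resulting connected graph on the sphere has no faces of degree less than $3$, so it has at most $3V-3$ edges. Thus
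$$\sum(6-i-2f)\ge6.\tag6$$

A term is positive only if $f=1$ and $i\le3$, and then it is at most $3$. Call such a disc a *leaf*. There are at least two leaves, and each has at least eleven consecutive outer spokes. The boundary arcs spanned by the runs of distinct leaves are disjoint, since the component is connected.

Call a boundary arc *long* if it is spanned by eleven consecutive outer spokes of a disc. If a subpath of $\partial\Delta$ contains the ends of all outer spokes of a component, it contains a long arc. This is clear for a single disc. Otherwise the complement of the subpath (or its base point, for the whole boundary) can interrupt the arc of only one leaf.

The discs cut off by a gap that is not clean form whole components, so such a gap contains a long arc. Hence a long arc that is minimal under inclusion is a fan. This proves 1. It also shows that every gap that is not clean contains a fan.

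Under the assumption of 2, the arc of each leaf contains one of the three corners. So a component has at most three leaves, and (6) gives $i+2f\le9$ for each of its discs. Such a disc has $14-i-f\ge5$ gaps, and an isolated disc has $14$. One of these gaps contains no corner, and it must be clean. $\Box$

## 9. The Upper Bound

**Lemma 9.1.** *For every fan $p$ there is a path $p'$, equal to $p$ in $\mathcal X$, with $\delta=|p|-|p'|>0$. The closed path $pp'^{-1}$ bounds a diagram of area $O(\delta|p|^2+T(C\delta)^2)$ and diameter $O(T(C|p|))$.*

**Proof.** Write $p=t_1'xy$, where
$$x=p_1t_2'p_2t_3'p_3t_4'p_4,\qquad y=t_5'p_5\cdots p_{10}t_{11}'.$$
Reversing the fan if necessary, we may assume that $|t_1'x|_q\le|y|_q$. Let $\sigma$ be the reflection in $t_1$, and put
$$p'=\sigma(x)\,\pi(y),$$
with $\pi(y)$ reduced. Then $\delta=1+|y|-|\pi(y)|>0$ and $|p|_q\le2\delta$. The reflection takes $W_1t_2\cdots t_4W_4$ to $(W_{11}t_{12}\cdots t_{14}W_{14})^{-1}$, and $\pi(y)=h_5^{-1}h_{11}$. So (5) gives
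$$pp'^{-1}=h_1^{-1}K(W)h_1\quad\text{in }\mathcal X_0.\tag7$$

Apply Lemma 8.1 to $p_6$. Replacing $W$ by $W\cdot g$ and each $h_j$ by $g^{-1}h_j$ preserves (5) and (7). Since $h_j^{-1}h_{j+1}=\pi(p_j)$, we may therefore assume that
$$|W|=O(|p|),\qquad|h_1|=O(|p|),\qquad|r(W)|\le|p_6|_a+C|p_6|_2.$$
By Lemma 7.1, the equality (7) has a diagram of area $O(\delta|p|^2)$ and diameter $O(|p|)$. In view of Lemma 5.1, it remains to show that
$$\operatorname{dist}(W)=O(|p|+T(C\delta)).\tag8$$

The elements $g$ for which $W\cdot g$ is defined form a subtree $\Omega$ of the Cayley tree of $F(\Theta)$. The $\theta$-edges of $p$ trace a walk in this tree starting at $h_1$. By Lemma 8.1, the part traced by each $p_j$ meets $\Omega$. The part traced by $p_6$ passes through $1$.

Suppose that $p_6$ traces an edge of $\Omega$ labeled by a working rule of phase $2$. Then at most $|p|$ rules lead from $W$ to an accepted configuration of phase $2$, which has length $O(|p|)$. Proposition 4.1 gives $\operatorname{dist}(W)=O(|p|)$.

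Otherwise all edges of phase $2$ traced by $p_6$ lie outside $\Omega$. Both $p_5$ and $p_7$ visit $\Omega$, so $y$ traverses each such edge at least twice, while the geodesic $\pi(y)$ traverses it at most once. Hence $|p_6|_2\le2\delta$. Also $|p_6|_a\le\delta$. So $|r(W)|=O(\delta)$, and Proposition 4.1 again gives (8). $\Box$

**Proposition 9.1.** *A closed path $w$ of length $n$ which is trivial in $\mathcal X$ bounds a diagram of diameter $O(T(Cn))$ and area*
$$O\Big(n^3+\sum_iT(Cn_i)^2\Big),$$
*for some positive integers $n_i$ with $\sum n_i\le n$.*

**Proof.** If $w$ is not trivial in $\mathcal X_0$, it contains a fan by Lemma 8.3. Shorten it by Lemma 9.1, keeping the base point, and repeat. Let the $n_i$ be the successive decreases of length. The process ends with a path trivial in $\mathcal X_0$, which we fill by Lemma 7.1. The areas add up to the stated bound.

Every intermediate path passes through the base point and has length at most $n$. So every vertex is within $n+O(T(Cn))$ of the base point. $\Box$

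**Proposition 9.2.** *A closed path $w$ of length $n$ which is trivial in $\mathcal X$ has area $O(n^2\mu(Cn))$.*

**Proof.** First suppose that $w$ lifts to a geodesic triangle in the $1$-skeleton of the universal cover of $\mathcal X$. By Lemma 9.1, its sides contain no fans. Take a diagram with the least number of discs, and choose a clean gap for each disc by Lemma 8.3. These gaps are disjoint.

Let $p=h^{-1}W_jh'$ be a chosen gap, and let $W_jV$ be a cyclic shift of $K(W)$. Removing the disc and the region between the two spokes replaces $p$ on the boundary by $\hat p=h^{-1}V^{-1}h'$. After doing this for all discs, we get a path $\hat w$ that is trivial in $\mathcal X_0$.

Replacing $W,h,h'$ by $W\cdot g,\,g^{-1}h,\,g^{-1}h'$ does not change $\hat p$ in $\mathcal X_0$. So by Lemma 8.1 we may assume that $|h|+|h'|+|W|=O(|p|)$. Then $|\hat w|=O(n)$, and $\hat w$ has area $O(n^2\mu(Cn))$ by Proposition 7.1.

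Also $p\hat p^{-1}=h^{-1}W_jVh$ in $\mathcal X_0$. By Proposition 7.1 and Lemma 5.1, this path has area $O(|p|^2\mu(Cn))$. Since $\sum|p|\le n$, the proposition holds for triangles.

For an arbitrary $w$, use the standard dyadic subdivision. Bisect $w$ repeatedly, and join the ends of each part by a geodesic. At level $j$ there are at most $2^j$ geodesic triangles of perimeter $O(n/2^j)$. The total area is
$$O\Big(n+\sum_j2^j(n/2^j)^2\mu(Cn)\Big)=O(n^2\mu(Cn)).\qquad\Box$$

## 10. The Lower Bound

Regard the paths $K(W)$, for all configurations $W$, as words in the free group on the edges of $\mathcal Y$. They are cyclically reduced and have length $14(|W|+1)$. A cyclic subword of $K(W)^{\pm1}$ containing two $t$-edges determines $W$, the sign, and its own position. So pieces have length at most $2|W|+1$, and every set of these words satisfies the small cancellation condition $C'(1/7)$.

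For a set $\Sigma$ of configurations, let $N(\Sigma)$ be the normal closure of $\{K(W):W\in\Sigma\}$. By Greendlinger's lemma [LS, Theorem V.4.4], every nontrivial reduced word in $N(\Sigma)$ contains more than $4/7$ of a cyclic shift of some $K(W)^{\pm1}$ with $W\in\Sigma$. Such a subword contains two $t$-edges.

Let $\Sigma_0$ be the set of all configurations. For $U\in N(\Sigma_0)$ put
$$\operatorname{supp}U=\{W:\ U\notin N(\Sigma_0\setminus\{W\})\}.$$
Then $\operatorname{supp}K(W)=\{W\}$. The support of a product of conjugates is contained in the union of the supports of the factors.

**Lemma 10.1.** *Let $\theta\in\Theta^{\pm1}$, and let $U\in\mathcal D_\theta\cap N(\Sigma_0)$ be a reduced closed path. Then $\varphi_\theta(U)\in N(\Sigma_0)$. If $W\in\operatorname{supp}U$, then $|W|\le|U|$, the rule $\theta$ applies to $W$, and $W\cdot\theta\in\operatorname{supp}\varphi_\theta(U)$.*

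**Proof.** Suppose that $U\in N(\Sigma)$ is nontrivial. Inside the subword given by Greendlinger's lemma, find a factorization $U=U_1(t_jW'_jt_{j+1})^{\pm1}U_2$ with $W'\in\Sigma$.

The $q$-edges do not cancel in a reduced product of generators of $\mathcal D_\theta$, and the heads $t_j$ are idle. So $U_1$, $t_j$ and $W'_j$ belong to $\mathcal D_\theta$. Thus $\theta$ applies to $W'$. The cyclic shift $K'$ of $K(W')^{\pm1}$ beginning with the displayed subword then lies in $\mathcal D_\theta$.

The path $U_1K'^{-1}U_1^{-1}U$ lies in $\mathcal D_\theta\cap N(\Sigma)$, and after reduction it is shorter than $U$. By induction, $U$ is a product of conjugates, by elements of $\mathcal D_\theta$, of words $K(W')^{\pm1}$. Here $W'\in\Sigma$, $|W'|\le|U|$, and $\theta$ applies to $W'$. Consequently
$$\varphi_\theta(U)\in N(\Sigma\cdot\theta),\tag9$$
where $\Sigma\cdot\theta$ consists of those $W'\cdot\theta$, $W'\in\Sigma$, that are defined.

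Take $\Sigma=\Sigma_0$. Any $W\in\operatorname{supp}U$ must occur among the $W'$, which proves all assertions but the last. If $\varphi_\theta(U)$ lay in $N(\Sigma_0\setminus\{W\cdot\theta\})$, then (9) for $\theta^{-1}$ would give $U\in N(\Sigma_0\setminus\{W\})$. $\Box$

**Proposition 10.1.** *Let $\Delta$ be any diagram over $\mathcal X$ with boundary label $K(W)$. There is a computation $W=V_0\to V_1\to\dots\to V_m=W_0$ such that $\Delta$ has diameter at least $m$ and has at least $C^{-1}\sum_{i<m}|V_i|$ cells.*

**Proof.** Consider any diagram over $\mathcal X$ without $\theta$-edges on its boundary. All its cells except hubs lie on $\theta$-annuli. So its boundary label is freely a product of conjugates of $K(W_0)^{\pm1}$ and of the outer labels of its outermost $\theta$-annuli.

The outer label $U$ of an annulus lies in $\mathcal D_\theta$ for some $\theta\in\Theta^{\pm1}$, and the inner label is $\varphi_\theta(U)$. By Lemma 10.1 and induction from the inside, all these labels lie in $N(\Sigma_0)$.

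Suppose that $V\ne W_0$ is in the support of the boundary label. Then it is in the support of the outer label $U$ of some outermost annulus. By Lemma 10.1, this annulus has at least $|U|/C\ge|V|/C$ cells, and $V\cdot\theta$ is in the support of the boundary label of the diagram inside it.

Start with $\Delta$ and $V=W$, and repeat this until $W_0$ is reached. We obtain the computation and $m$ nested annuli. A path from inside the last annulus to $\partial\Delta$ contains a $\theta$-edge of each of them. $\Box$

## 11. Proof of Theorem 1.1

Let $K(u)$ be the word in the generators of $G$ obtained from $K(W(u))$ by collapsing the maximal tree. It is a fixed word with $28$ copies of $u^{\pm1}$ inserted. So $K$ is injective and computable in linear time. By Lemma 5.1 and Proposition 10.1, $K(u)=1$ if and only if $W(u)$ is accepted. By Proposition 4.1, this means $u\in L$. This is property 1.

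For each $n\ge1$ there is an accepted $W$ of length $O(n)$ such that every computation from $W$ to $W_0$ passes through a configuration with at least $T(n)$ tape letters. Indeed, if $T(n)=\operatorname{time}(u)$ with $|u|\le n$, take $W(u)$. If $T(n)=n$, apply a reduced history of phase $1$ and length $n$ to $W_0$.

One rule changes the number of tape letters by $O(1)$, and $W_0$ has none. So such a computation has length at least $T(n)/C$, and the lengths of its configurations add up to at least $T(n)^2/C$. By Proposition 10.1, the smallest isodiametric function is $\succeq T$ and $d\succeq T^2$. Propositions 9.1 and 9.2 now give properties 2 and 3.

A nonnegative superadditive function $S$ satisfies $S(m)/m\le2S(n)/n$ for $1\le m\le n$. So in case (a) we have $n^2\mu(n)=O(T(Cn)^2)$, and property 3 gives $d\preceq T^2$.

In case (b), let $S$ be superadditive and equivalent to $T^2$. The sum in Proposition 9.1 is $O(S(Cn)+n)$. Hence $d\preceq n^3+T^2\preceq T^2$. $\Box$

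## 12. Proof of Theorem 1.2

The spectrum contains $1$ and misses the interval $(1,2)$ [Bow]. Let $\alpha\ge2$. Logarithms are binary.

Suppose that a Dehn function $d$ is equivalent to $n^\alpha$. Then $\log d(n)=\alpha\log n+O(1)$ for large $n$. Put $n=2^{2^m}$, and let $\Phi(m,k,y,z)$ be the following statement:

> $y$ encodes a van Kampen diagram whose boundary word $w$ has length at most $n$, and $z$ does not encode a diagram for $w$ with fewer than $2^k$ cells.

This can be checked in polynomial time. For large $b$, least-area diagrams for trivial words of length at most $n$ have encodings of length $n^b=2^{b2^m}$, and $\log d(n)\le b2^m$. So for large $m$,
$$a_m=\lfloor\log d(n)\rfloor=\alpha2^m+O(1).$$
Thus $\alpha$ is $\Sigma_2$-approximable.

Conversely, let $b$ and $\Phi$ witness that $\alpha$ is $\Sigma_2$-approximable. Choose $b'$ such that a pair $(k,y)$ fits in $2^{b'2^m}$ bits and $\Phi$ can be evaluated in $2^{b'2^m}$ steps. We construct a machine which accepts every nonempty binary word, accepting very short words at once.

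On an input of length $n$, the machine finds the largest $m$ with $2^{b'2^m}\le n$. It reads a pair $(k,y)$ from the beginning of the input, and accepts at once if $k>b2^m$. This takes time proportional to $n$. Then it chooses one of two branches.

1. It guesses $z$, and accepts if $\Phi(m,k,y,z)$ is false.
2. It runs a binary counter up to $2^j$, where $j=\big\lfloor k\lfloor\log n\rfloor/2^{m+1}\big\rfloor$, and accepts.

If $\forall z\,\Phi(m,k,y,z)$ fails, the first branch accepts in time $O(n)$. If it holds, only the second branch accepts, in time proportional to $n+2^j$. In that case $k\le a_m$, and for large $n$ equality is attained by some input of length $n$.

Since $\log n<b'2^{m+1}$, we have
$$\frac{a_m\lfloor\log n\rfloor}{2^{m+1}}=\frac\alpha2\log n+O(1).$$
So the time function of this machine lies between two positive multiples of the superadditive function $n^{\alpha/2}$. By Theorem 1.1, $n^\alpha$ is equivalent to the Dehn function of a finitely presented group. $\Box$
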